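\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Buckley-Leverett system with Darcy's law.\\
Solvability for almost every flux and injection rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
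We prove that the multidimensional Buckley-Leverett system, with Darcy's law and without capillarity, has global entropy solutions for almost every fractional flow function and almost every schedule of injection rates, in the sense of prevalence. The total mobility and the initial and boundary saturations are arbitrary. The result follows from a strong compactness theorem, which holds under two explicit conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

The Buckley-Leverett system is the basic model for the displacement of oil by water in a porous medium. In its simplest form it reads
\[
\partial_t u+\dv\big(g(u)\bv\big)=0,\qquad h(u)\bv=-\nabla p,\qquad \dv\bv=0 .
\]
The saturation $u$ develops shocks, so the elliptic equation gives no derivative of the velocity $\bv$. The theory of scalar conservation laws, on the other hand, needs some regularity of $\bv$ to give compactness of $u$. For this reason the global existence of entropy solutions in two or more dimensions is a long-standing problem, see Chemetov, Neves \cite{CN} and Eymard, Gallou\"et, Herbin \cite{EGH}.

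Most global results concern a modified system. For the model with capillary pressure we refer to Antontsev, Kazhikhov, Monakhov \cite{AKM}, Arbogast \cite{Ar} and Chen \cite{Ch}. Chemetov, Neves \cite{CN} added Brinkman's viscosity to Darcy's law and obtained entropy solutions by the kinetic method. Related regularizations were studied by Coclite, Karlsen, Mishra, Risebro \cite{CKMR} and Coclite, Mishra, Risebro, Weber \cite{CMRW}. For Darcy's law itself, Schroll, Tveito \cite{ST} constructed smooth solutions locally in time. Luckhaus, Plotnikov \cite{LP} considered a stationary version and gave sufficient conditions for the strong convergence of viscous approximations. For a related model driven by gravity, Castro, Faraco, Gebhard \cite{CFG} constructed local entropy solutions starting from an analytic interface. When $g$ is linear, mixing solutions can be built by convex integration, see Sz\'ekelyhidi \cite{Sz} and Mengual \cite{Me}. We know of no earlier global existence theorem for entropy solutions of the coupled system with general data.

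\smallskip
Here we add no term to the equations. We prove that entropy solutions exist for all bounded data, and that vanishing capillarity approximations converge strongly along subsequences, under two conditions (Theorem \ref{main}).
\begin{itemize}
\item[(G)] On every interval $I$, the flux $g$ deviates from its chord by at least a constant times $|I|^\kappa$, for some $\kappa<2$.
\item[(W)] The rates of sufficiently many wells fluctuate on all time scales.
\end{itemize}
Both conditions hold for \emph{almost every} $g\in C^{1,\vartheta}$, where $0\le\vartheta<1$ is arbitrary, and \emph{almost every} continuous schedule of rates (Theorem \ref{ae}). In particular, an arbitrarily small change of the flux and of the rates makes any model globally solvable, for all saturation data at once. In the plane it is enough to vary two boundary flux patterns, for instance the rates of two injectors that feed one producer. In higher dimensions we use distributed sources. There is no restriction on the mobility ratio, so displacements that are unstable to viscous fingering are included. The porosity and the permeability may be discontinuous.

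The result has clear limits. Condition (G) excludes $g\in C^2$, and (W) excludes constant rates, so we do not settle the problem for a prescribed smooth flux. Nothing is claimed about uniqueness. Neither condition can simply be deleted from the compactness theorem (Remark \ref{sharp}).

\smallskip
The proof has two new ingredients. First, under (G) an entropy and its flux can be prescribed independently, up to a small error. Second, from the pressure of a single solution one can extract, scale by scale, the pressure that each well would create if it operated alone. The other tools are known. We use compensated compactness (Murat \cite{Mu}, Tartar \cite{Ta1}) in a quantitative form. As in \cite{LP}, the entropy balances serve to control the pressure gradient. The last step is the localization argument of Tartar \cite{Ta2} and G\'erard \cite{Ge}, developed for conservation laws by Panov \cite{Pa}. The regularizing effect of irregular time dependence is known for scalar conservation laws, see Lions, Perthame, Souganidis \cite{LPS} and Chouk, Gess \cite{CG}. Galeati, Gubinelli \cite{GG} formulated such effects in terms of prevalence.

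\section{The porous-media model}

Let $m(x)$ be the porosity, $K(x)$ the permeability and $u\in[0,1]$ the saturation of water. Without gravity and capillarity the two phases have the same pressure $p$, and their velocities are $\bv_i=-K\lambda_i(u)\nabla p$, where $\lambda_1,\lambda_2$ are the mobilities. We put
\[
\bv:=\bv_1+\bv_2,\qquad h:=\frac1{\lambda_1+\lambda_2},\qquad g:=\frac{\lambda_1}{\lambda_1+\lambda_2}.
\]
The flow is driven by a normal flux $b$ on the boundary and by sources $q=q^+-q^-$ in the interior. The sources inject a mixture with water fraction $c$. Conservation of the two phases gives
\begin{align}
m\,\partial_t u+\dv\big(g(u)\bv\big)&=c\,q^+-g(u)\,q^-,\label{sat}\\
h(u)\bv=-K\nabla p,\qquad \dv\bv&=q.\label{darcy}
\end{align}
We call \eqref{sat}--\eqref{darcy} the \textbf{Darcy B-L system}. The quasi-stationary model of \cite{CN} is obtained by taking $m=K=1$, $q=0$ and adding $-\nu\Delta\bv$ to the left side of Darcy's law.

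\section{Notation and auxiliary results}

Let $T>0$ be arbitrary and let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz domain with boundary $\Gamma$ and outer normal $\mathbf n$. We write $\Omega_T=(0,T)\times\Omega$ and $\Gamma_T=(0,T)\times\Gamma$. Functions on $\Omega_T$ or $(0,T)$ are \emph{extended by zero} whenever a Fourier multiplier is applied, and $\|\cdot\|_r$ is the norm of $L^r(\R^{1+d})$. The operators $\nabla$ and $\dv$ act on $x$, while $\Dv$ is the divergence in $(t,x)$.

Fix an even $\varrho\in C_c^\infty(-1,1)$ with $0\le\varrho\le1$ and $\varrho=1$ on $[-\frac12,\frac12]$. Let $(\tau,\xi)$ be the variables dual to $(t,x)$. We denote by $R_j$ and $S_j$ the multipliers with symbols $\varrho(2^{-j}\tau)$ and $\varrho(2^{-j}|\xi|)$. They are bounded on every $L^r$, $1\le r\le\infty$, uniformly in $j$. For $0<\ell\le1$ we set
\[
J_\ell:=(\ell^{-2}-\Delta_{t,x})^{-1/2},\qquad [w]_\ell:=\|J_\ell w\|_2 .
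\]
The operator $J_\ell$ is the convolution with a positive kernel of mass $\ell$. The operators $J_\ell\partial_t$ and $J_\ell\nabla$ are bounded on $L^r$, $1<r<\infty$, uniformly in $\ell$.

For $\omega\in BV(\Omega)\cap L^\infty(\Omega)$ and $0<\ell\le1$ there is $\chi\in C_c^\infty(\Omega_T)$ with
\begin{equation}\label{cut}
|\chi|\le C,\qquad|\nabla_{t,x}\chi|\le C\ell^{-1/2},\qquad\|\chi-\omega\|_{L^1(\Omega_T)}\le C\ell^{1/2}.
\end{equation}
To obtain it, set $\omega$ equal to zero within distance $2\ell^{1/2}$ of $\partial\Omega_T$ and mollify at scale $\ell^{1/2}$.

A \emph{pattern} of wells is an element of the Hilbert space
\[
\cH:=\Big\{f=(q,b)\in L^2(\Omega)\times L^2(\Gamma):\ \int_\Omega q=\int_\Gamma b\Big\},
\qquad\langle f,\varphi\rangle:=\int_\Omega q\varphi-\int_\Gamma b\varphi .
\]
A \emph{conductivity} is a measurable function $a$ on $\Omega$ with $0<a_0\le a\le a_1<\infty$. We denote by $P[a]f\in H^1(\Omega)$ the solution with zero mean of
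\[
\int_\Omega a\,\nabla P[a]f\cdot\nabla\varphi=\langle f,\varphi\rangle\qquad\text{for all }\varphi\in H^1(\Omega).
\]
If $\tilde a$ has the same bounds as $a$, subtracting the two equations gives
\begin{equation}\label{cont}
a_0\|\nabla P[\tilde a]f-\nabla P[a]f\|_{L^2(\Omega)}\le\|(\tilde a-a)\nabla P[a]f\|_{L^2(\Omega)}.
\end{equation}
The next result is the estimate of Meyers \cite{Mey}, extended to Neumann problems on Lipschitz domains by Gr\"oger \cite{Gr}. It applies because $\cH$ embeds in the dual of $W^{1,r'}(\Omega)$ for $r$ close to $2$.

\begin{proposition}\label{meyers}
There are $r>2$ and $C$, depending only on $\Omega,a_0,a_1$, such that $\|P[a]f\|_{W^{1,r}(\Omega)}\le C\|f\|_{\cH}$.
\end{proposition}

Let $X\subset\cH$ be the closed linear span of a countable set $\mathcal F$. We call $X$ \emph{spanning} if, for every conductivity $a$, the vectors $\nabla P[a]f(x)$, $f\in\mathcal F$, span $\R^d$ for a.e.\ $x\in\Omega$. Convergence in $L^2$ implies convergence a.e.\ along a subsequence, so this property does not depend on the choice of $\mathcal F$.

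\begin{proposition}\label{span}
The following subspaces are spanning:
\begin{itemize}
\item[(i)] for $d=2$, the span of any two linearly independent patterns $(0,b_1)$ and $(0,b_2)$;
\item[(ii)] for any $d$, the space of all patterns $(q,0)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We use the following theorem of J\"a\"askel\"ainen \cite{Ja}, which extends work of Alessandrini, Nesi \cite{AN}. \emph{Let $F_1,F_2\in W^{1,2}_{\rm loc}$ solve the same equation $F_{\bar z}=\mu F_z+\nu\overline{F_z}$ in a planar domain, with $\||\mu|+|\nu|\|_\infty<1$. If no nontrivial real combination of $F_1,F_2$ is constant, then $\operatorname{Im}\big((F_1)_z\overline{(F_2)_z}\big)\ne0$ a.e.}

Let $\dv(a\nabla p)=0$ in $\Omega$. On a disc $D\subset\Omega$ take $p^*$ with $\nabla p^*=a(-\partial_2p,\partial_1p)$ and put $F=p+ip^*$. Then
\[
F_z=(1+a)p_z,\qquad F_{\bar z}=\frac{1-a}{1+a}\,\overline{F_z}.
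\]
So $F$ is quasiregular, and hence constant or open. By connectedness, $p$ is constant in $\Omega$ if it is constant on some disc.

Now let $p_i=P[a](0,b_i)$. A nontrivial combination of $p_1,p_2$ has a nonzero Neumann datum, so it is not constant on $D$. The quoted theorem gives $\det(\nabla p_1,\nabla p_2)\ne0$ a.e.\ in $D$.

(ii) If $\varphi\in H^1(\Omega)$ and $\int_\Omega a\nabla P[a](q,0)\cdot\nabla\varphi=0$ for all $q$ with zero mean, then $\varphi$ is constant. Hence the fields $\nabla P[a](q,0)$ are dense in $\nabla H^1(\Omega)$, which contains all constant vectors.
\end{proof}

\section{Statement of the Darcy B-L system}

We study the following problem, denoted by \textbf{IBVP}.

\smallskip
\textit{Find $(u,\bv)$ solving \eqref{sat}--\eqref{darcy} in $\Omega_T$, with}
\[
\bv\cdot\mathbf n=b,\quad u=u_b\quad\text{on }\Gamma_T,\qquad u|_{t=0}=u_0\quad\text{in }\Omega .
\]
We call $\sigma(t):=(q(t),b(t))$ the \emph{schedule}. Throughout we assume
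\begin{equation}\label{data}
\begin{gathered}
g,h\in W^{1,\infty}(0,1),\qquad g(0)=0,\quad g(1)=1,\qquad \min h>0,\\
m,K\in BV(\Omega)\cap L^\infty(\Omega),\qquad \inf m>0,\quad\inf K>0,\\
\sigma\in L^\infty(0,T;\cH),\qquad u_0,\,u_b,\,c\ \text{ measurable with values in }[0,1].
\end{gathered}
\end{equation}
We extend $g$ by constants outside $[0,1]$ and put $L:=\|g'\|_{L^\infty}$. Every measurable $u:\Omega_T\to[0,1]$ determines the solution of \eqref{darcy} with $\bv\cdot\mathbf n=b$, namely
\begin{equation}\label{vel}
a:=K/h(u),\qquad p(t):=P[a(t)]\sigma(t),\qquad\bv[u]:=-a\nabla p .
\end{equation}
We fix $r>2$ by Proposition \ref{meyers}. Then $\nabla p$ and $\bv[u]$ are bounded in $L^\infty(0,T;L^r(\Omega))$ independently of $u$.

\begin{definition}
An entropy pair is a pair $(\eta,\psi)$ of functions on $[0,1]$ with $\eta\in C^2$, $\psi$ Lipschitz and $\psi'=\eta'g'$. Convexity is not required. It is a boundary pair if $\eta$ is the restriction of a convex function in $C^2(\R)$ with $\eta(k)=\eta'(k)=0$ for some $k\in\R$, and $\psi(u)=\int_k^u\eta'g'$.
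\end{definition}

Boundary pairs satisfy $|\psi|\le L\eta$. With an entropy pair we associate the source
\[
\Sigma(u):=\eta'(u)\big(c-g(u)\big)q^++\psi(u)\,q .
\]
As in \cite{CN}, the boundary condition for $u$ is understood in the sense of Otto \cite{Ot}.

\begin{definition}\label{sol}
A pair $(u,\bv)$ is an entropy solution of the \textbf{IBVP} if $0\le u\le1$, $\bv=\bv[u]$, and
\begin{equation}\label{ent}
\begin{split}
\iint_{\Omega_T}\big(m\,\eta(u)\phi_t&+\psi(u)\,\bv\cdot\nabla\phi+\Sigma(u)\phi\big)\\
&+\int_{\Gamma_T}L|b|\,\eta(u_b)\phi+\int_\Omega m\,\eta(u_0)\phi(0)\ge0
\end{split}
\end{equation}
for all boundary pairs and all nonnegative $\phi\in C_c^\infty((-\infty,T)\times\R^d)$.
\end{definition}

Taking $\eta$ affine on $[0,1]$, with $k<0$ and with $k>1$, we recover \eqref{sat} in the sense of distributions. It follows that the entropy inequalities hold in $\Omega_T$ for all convex entropies.

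We now state the two conditions. For an interval $I$, let $g_I$ be the affine function that agrees with $g$ at the end points of $I$.

\medskip
\noindent\textbf{(G)} \textit{There are $\kappa\in[1,2)$ and $c_g>0$ such that $\max_I|g-g_I|\ge c_g|I|^\kappa$ for every closed interval $I\subset[0,1]$.}

\medskip
For comparison, a uniformly convex flux satisfies this inequality with $\kappa=2$.

\begin{definition}\label{exc}
The schedule $\sigma$ excites the pattern $f\in\cH$ if for every $\beta>0$ there are $\alpha>0$, $C$, and Lipschitz functions $\theta_j:\R\to\R$, $j\ge0$, such that
\begin{equation}\label{code}
|\theta_j|+2^{-j}|\theta_j'|\le C2^{\beta j},\qquad
\|R_j(\theta_j\sigma)-f\|_{L^2(0,T;\cH)}\le C2^{-\alpha j}.
\end{equation}
\end{definition}

Thus $f$ can be recovered by correlating $\sigma$ with a suitable signal over time windows of length $2^{-j}$.

\medskip
\noindent\textbf{(W)} \textit{The schedule $\sigma$ excites every element of a countable set $\mathcal F\subset\cH$ whose closed linear span is spanning.}

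\begin{theorem}\label{main}
Assume \eqref{data}, {\rm(G)} and {\rm(W)}. Then the \textbf{IBVP} has an entropy solution
\[
(u,\bv)\in L^\infty(\Omega_T)\times L^\infty(0,T;L^r(\Omega)).
\]
Moreover, the set of all entropy solutions, for all choices of $u_0,u_b,c$, is relatively compact in $L^1(\Omega_T)\times L^2(\Omega_T)$.
\end{theorem}

\begin{remark}\label{sharp}\rm
Let $m=K=h=1$, $q=0$ and $b=\mathbf e(t)\cdot\mathbf n$, so that $\bv=\mathbf e(t)$. If $e_2=0$, then $u^n=\sin^2(nx_2)$ is an entropy solution for every $g$, with its own traces as data. If $g(u)=u$, the same is true of $u^n=\sin^2\big(n(x_2-\int_0^te_2)\big)$ for every $\mathbf e$. So compactness can fail when either (W) or (G) is dropped.
\end{remark}

\section{Existence of entropy solution}

\subsection{Parabolic approximation}

For $0<\eps\le1$ we add the capillary term $\eps\Delta u$ to the right side of \eqref{sat} and keep \eqref{darcy}. On $\Gamma_T$ we use the condition $\eps\partial_{\mathbf n}u+L|b|(u-u_b)=0$ from \cite{CN}. The weak form of this problem is
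\begin{equation}\label{par}
\frac{d}{dt}\int_\Omega mu\varphi+\eps\int_\Omega\nabla u\cdot\nabla\varphi=\Lambda[u](\varphi)\quad\text{for all }\varphi\in H^1(\Omega),\qquad u(0)=u_0,
\end{equation}
where
\[
\Lambda[u](\varphi):=\int_\Omega\Big(g(u)\bv[u]\cdot\nabla\varphi+\big(cq^+-g(u)q^-\big)\varphi\Big)-\int_\Gamma\big(g(u)b+L|b|(u-u_b)\big)\varphi .
\]

The following notion covers both the solutions of \eqref{par} and entropy solutions.

\begin{definition}
Let $0\le\eps\le1$. A measurable $u:\Omega_T\to[0,1]$ is an $(\eps,C_0)$-quasi-solution if $\sqrt\eps\,\|\nabla u\|_{L^2(\Omega_T)}\le C_0$ and, for every entropy pair,
\begin{equation}\label{quasi}
\partial_t\big(m\eta(u)\big)+\dv\big(\psi(u)\bv[u]-\eps\nabla\eta(u)\big)=\mu\quad\text{in }\mathcal D'(\Omega_T),
\end{equation}
where $\mu$ is a measure with $|\mu|(\Omega_T)\le C_0(\|\eta\|_{C^2}+\|\psi\|_{L^\infty})$. For $\eps=0$ the terms containing $\nabla u$ are omitted.
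\end{definition}

\begin{proposition}\label{approx}
Assume \eqref{data}. There is $C_0$, independent of $\eps,u_0,u_b,c$, with the following properties.
\begin{itemize}
\item[(i)] Problem \eqref{par} has a solution $u^\eps\in L^2(0,T;H^1(\Omega))$ that is an $(\eps,C_0)$-quasi-solution. It satisfies \eqref{ent} with $\psi(u)\bv$ replaced by $\psi(u^\eps)\bv[u^\eps]-\eps\nabla\eta(u^\eps)$.
\item[(ii)] Every entropy solution is a $(0,C_0)$-quasi-solution.
\end{itemize}
\end{proposition}

The proof is given in Section \ref{s:approx}.

\subsection{The passage to the limit as $\eps\to0$}

Theorem \ref{main} rests on the following compactness result.

\begin{theorem}\label{compact}
Assume \eqref{data}, {\rm(G)} and {\rm(W)}. Let $u^n$ be $(\eps_n,C_0)$-quasi-solutions, where $0\le\eps_n\to0$. Then, along a subsequence, $u^n\to u$ in $L^1(\Omega_T)$ and $\bv[u^n]\to\bv[u]$ in $L^2(\Omega_T)$.
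\end{theorem}

\subsubsection{Outline of the argument}

Under (G), any pair of Lipschitz functions $(A,B)$ is a uniform limit of entropy pairs. Therefore \eqref{quasi} controls $\partial_tA(u)$ and $\dv(B(u)\bv)$ \emph{separately}. The choice $B=h$ controls $\Delta p$. So, on small scales, $u$ is almost independent of $t$ and $\nabla p$ is almost independent of $x$. The only oscillations of $u$ that remain possible are layers parallel to the flow.

Next, the pressure equation is linear in $\sigma$, and its coefficient is almost frozen on a short time window. Multiplying it by $\theta_j$ and averaging in time, we find that $R_j(\theta_jp)$ almost solves the pressure equation with datum $f$. We show that the gradients of these functions form a Cauchy sequence in $j$, uniformly in $n$. The layers must be parallel to the limit gradient, for every excited $f$. By (W) these gradients span $\R^d$, so there are no layers.

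\subsubsection{Proof of Proposition \ref{approx}}\label{s:approx}

(i) For $w\in L^2(0,T;H^{3/4}(\Omega))$ let $\bar w$ be its truncation to $[0,1]$. Let $u$ solve the linear problem obtained from \eqref{par} by writing $\Lambda[\bar w]$ on the right. The functional $\Lambda[\bar w]$ is bounded in $L^2(0,T;H^1(\Omega)^*)$ independently of $w$. It depends continuously on $w$, by \eqref{cont} and the trace theorem. By the Aubin-Lions lemma, the continuous map $w\mapsto u$ has relatively compact range in $L^2(0,T;H^{3/4}(\Omega))$. Schauder's theorem gives a fixed point $u$.

For $\varphi=(u-1)^+$ and for $\varphi=\min(u,0)$, the value $\Lambda[\bar u](\varphi)$ equals, respectively,
\[
\int_\Omega(c-1)q^+\varphi-\int_\Gamma L|b|(1-u_b)\varphi\le0,\qquad
\int_\Omega cq^+\varphi+\int_\Gamma L|b|u_b\varphi\le0 .
\]
Testing with these functions shows that $0\le u\le1$. Hence $u$ solves \eqref{par}.

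Now test \eqref{par} with $\eta'(u)\phi$. We use the identity
\[
g(u)\nabla(\eta'(u)\phi)=\nabla\big((g\eta'-\psi)(u)\phi\big)+\psi(u)\nabla\phi
\]
and the pressure equation, and obtain
\begin{multline*}
\iint_{\Omega_T}\Big(m\eta(u)\phi_t+\big(\psi(u)\bv-\eps\nabla\eta(u)\big)\cdot\nabla\phi+\Sigma(u)\phi\Big)+\int_\Omega m\eta(u_0)\phi(0)\\
=\iint_{\Omega_T}\eps\eta''(u)|\nabla u|^2\phi+\int_{\Gamma_T}\big(\psi(u)b+L|b|\eta'(u)(u-u_b)\big)\phi .
\end{multline*}
For a boundary pair the last bracket is at least $-L|b|\eta(u_b)$, by convexity and $|\psi|\le L\eta$. This is the stated form of \eqref{ent}. Taking $\eta=u^2$ and $\phi=\phi(t)$ nonincreasing and tending to $1$ on $[0,T)$, we get $\eps\|\nabla u\|^2_{L^2(\Omega_T)}\le C$. Finally, \eqref{quasi} holds with $\mu=\Sigma(u)-\eps\eta''(u)|\nabla u|^2$.

(ii) Take a boundary pair with $k=-1$, and let $\mathcal D(\phi)$ be the left side of \eqref{ent}. Let $\phi\in C_c^\infty(\Omega_T)$ with $0\le\phi\le1$. Choose a nonincreasing $\phi_1(t)$ with $\phi\le\phi_1\le1$ that vanishes near $T$. Then
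\[
0\le\mathcal D(\phi)\le\mathcal D(\phi_1)\le C\|\eta\|_{C^2[0,1]} .
\]
This proves \eqref{quasi} for such pairs. An arbitrary $\eta\in C^2[0,1]$ has an extension $\tilde\eta\in C_c^2(-1,2)$ with comparable norm. It is the difference of the convex functions $\tilde\eta+M(\cdot+1)^2$ and $M(\cdot+1)^2$, where $M=\|\tilde\eta''\|_{L^\infty}$. An additive constant in $\psi$ adds a multiple of $q$ to $\mu$. The general case follows. \qed

\subsubsection{Complete proof of the passage to the limit}

We begin with the consequence of (G).

\begin{lemma}\label{pairs}
Assume {\rm(G)} and put $N=6/(2-\kappa)$. Let $A,B$ be Lipschitz on $[0,1]$. For every $\delta\in(0,1]$ there is an entropy pair such that, with $C$ independent of $\delta$,
\[
\|\eta-A\|_{L^\infty}+\|\psi-B\|_{L^\infty}\le C\delta,\qquad\|\eta\|_{C^2}\le C\delta^{-N}.
\]
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $n=\lceil\delta^{-1/(2-\kappa)}\rceil$ equal intervals $I=[k_-,k_+]$. Note that $n^{-1}\le n^{\kappa-2}\le\delta$. Let $k_I\in I$ be a maximum point of $|g-g_I|$. By (G), its distance to $k_\pm$ is at least $c_gn^{-\kappa}/(2L)$. Let $\zeta_I$ be the tent function supported in $I$ with peak $\zeta_I(k_I)=1$. Then
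\[
\Big|\int_I\zeta_I'g'\Big|=|(g-g_I)(k_I)|\Big(\frac1{k_I-k_-}+\frac1{k_+-k_I}\Big)\ge c_gn^{1-\kappa}.
\]
Let $A_n$ be the piecewise affine interpolant of $A$ at the nodes. We define $\gamma_I$ by
\[
\int_I(A_n+\gamma_I\zeta_I)'g'=B(k_+)-B(k_-).
\]
Then $|\gamma_I|\le Cn^{\kappa-2}\le C\delta$. Put $\eta_0=A_n+\sum_I\gamma_I\zeta_I$ and $\psi_0(u)=B(0)+\int_0^u\eta_0'g'$. These functions agree with $A$ and $B$ at the nodes, and $\int_I|\eta_0'|\le C\delta$ for each $I$. Hence they are within $C\delta$ of $A$ and $B$.

The derivative $\eta_0'$ is bounded by $Cn^2$ and has at most $2n$ jumps, so its total variation is at most $Cn^3$. Extend $\eta_0$ affinely and let $\eta$ be its mollification at scale $n^{-4}$. Then $\|\eta-\eta_0\|_{W^{1,1}(0,1)}\le C/n$ and $\|\eta\|_{C^2}\le Cn^6$. We take $\psi(u)=B(0)+\int_0^u\eta'g'$.
\end{proof}

For a quasi-solution $u$ we write $\bG:=\mathbf 1_{\Omega_T}\nabla p$, with $p$ from \eqref{vel}. From now on the constants $C$ do not depend on $u$, $\eps$, $\ell$, $j$ or $n$. They may depend on $C_0$.

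\begin{lemma}\label{frozen}
There is $s\in(0,\frac12)$, depending only on $\kappa$ and $r$, with the following property. Let $A$ be Lipschitz and $\omega\in BV(\Omega)\cap L^\infty(\Omega)$. Then
\[
\big[\partial_t\big(\mathbf 1_{\Omega_T}\omega A(u)\big)\big]_\ell+\big[\dv\big(\theta A(u)\bG\big)\big]_\ell+\big[\nabla(\theta\bG)\big]_\ell\le C\ell^s
\]
for every $(\eps,C_0)$-quasi-solution $u$, every $\ell\in(0,1]$ with $\ell\ge\eps$, and every Lipschitz $\theta=\theta(t)$ with $|\theta|+\ell|\theta'|\le1$.
\end{lemma}

\begin{proof}
Put $2s=\min\{\frac1{4N},\frac{r-2}{4r}\}$. The first two terms have the form $[\Dv\bY]_\ell$, where
\[
\bY=\mathbf 1_{\Omega_T}\,\theta\,\omega_1\big(mA_1(u),\,B_1(u)\bv\big),\qquad\omega_1\in BV(\Omega)\cap L^\infty(\Omega).
\]
For the first term we take $\theta=1$, $\omega_1=\omega/m$ and $(A_1,B_1)=(A,0)$. For the second we take $\omega_1=1/K$ and $(A_1,B_1)=(0,-Ah)$. In both cases $\theta'A_1=0$.

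Let $(\eta,\psi)$ approximate $(A_1,B_1)$ as in Lemma \ref{pairs}, with $\delta=\ell^{1/(4N)}$. Let $\chi$ approximate $\omega_1$ as in \eqref{cut}. Put
\[
\bU=\big(m\eta(u),\ \psi(u)\bv-\eps\nabla\eta(u)\big).
\]
Then $\Dv\bU=\mu$ in $\Omega_T$, with $|\mu|(\Omega_T)\le C\ell^{-1/4}$. Since $\eps\le\ell$, we have $\|\eps\nabla\eta(u)\|_{L^2(\Omega_T)}\le C\ell^{1/4}$. By H\"older's inequality and the $L^r$ bound on $\bv$,
\[
\|\bY-\theta\chi\bU\|_2\le C\big(\delta+\ell^{1/4}+\ell^{(r-2)/(4r)}\big)\le C\ell^{2s}.
\]
On $\R^{1+d}$ we have
\[
\Dv\bY=\Dv(\bY-\theta\chi\bU)+\theta\,\bU\cdot\nabla_{t,x}\chi+\theta'\chi\,m\,\eta(u)+\theta\chi\mu .
\]
The second term on the right is $O(\ell^{-1/2})$ in $L^2$. The third is $O(\delta/\ell)$ in $L^2$, because $\theta'A_1=0$. Hence $F:=J_\ell\Dv\bY$ can be written as $F_1+F_2$, with
\[
\|F_1\|_1\le C\ell^{3/4},\qquad\|F_2\|_2\le C\ell^{2s}.
\]
Also $\|F\|_2+\|F\|_r\le C$. We split the integral of $F^2$ at the level $|F|=M:=\ell^{-1/4}$ and get
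\[
\|F\|_2^2\le M\|F_1\|_1+\|F\|_2\|F_2\|_2+M^{2-r}\|F\|_r^r\le C\ell^{2s}.
\]

For the last term of the lemma, take $\chi$ from \eqref{cut} with $\omega=1$. As $\bG$ is a gradient in $\Omega_T$,
\[
\operatorname{curl}(\theta\bG)=\operatorname{curl}\big(\theta(1-\chi)\bG\big)+\theta\,\nabla\chi\wedge\bG .
\]
So $[\operatorname{curl}(\theta\bG)]_\ell\le C\ell^{2s}$. The case $A=1$ above gives $[\dv(\theta\bG)]_\ell\le C\ell^s$. By Plancherel's theorem these two bounds control $[\nabla(\theta\bG)]_\ell$.
\end{proof}

The next lemma is a quantitative form of a classical product theorem of compensated compactness \cite{Ta1}. It allows us to take a coefficient out of a time average.

\begin{lemma}\label{product}
For $w,\bW\in L^2(\R^{1+d})$ and $\ell=2^{-j}$,
\[
\big\|S_j\big(R_j(w\bW)-w\,R_j\bW\big)\big\|_1\le C\big([\partial_tw]_\ell\|\bW\|_2+\|w\|_2[\nabla\bW]_\ell\big).
\]
\end{lemma}

\begin{proof}
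By scaling we may take $j=0$. Denote the bilinear expression on the left by $\mathcal B(w,\bW)$. Clearly $\|\mathcal B(w,\bW)\|_1\le C\|w\|_2\|\bW\|_2$. Let $w'$ be the part of $w$ with frequencies in $\{|\tau|\le1+|\xi|/2\}$, and $\bW'$ the part of $\bW$ with frequencies in $\{|\xi|\le1+|\tau|/2\}$. Then
\[
\|w-w'\|_2\le C[\partial_tw]_1,\qquad\|\bW-\bW'\|_2\le C[\nabla\bW]_1 .
\]
So it is enough to estimate $\mathcal B(w',\bW')$.

Frequencies $(\tau_1,\xi_1)$ of $w'$ and $(\tau_2,\xi_2)$ of $\bW'$ interact through the symbol
\[
\varrho(|\xi_1+\xi_2|)\big(\varrho(\tau_1+\tau_2)-\varrho(\tau_2)\big).
\]
On its support $|\xi_1|\le1+|\xi_2|$ and $|\tau_2|\le1+|\tau_1|$. Combining the four inequalities gives $|\xi_1|\le3+|\xi_1|/4$, so $|\xi_1|\le4$ and $|\tau_1|\le3$. We may therefore replace $w'$ by its part $w''$ with frequencies in this bounded set. It satisfies $\|\partial_tw''\|_2\le C[\partial_tw]_1$. If $\check\varrho$ is the kernel of $R_0$, then
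\[
\|\mathcal B(w'',\bW')\|_1\le C\int|\check\varrho(t')|\,\|w''(\cdot-t',\cdot)-w''\|_2\|\bW'\|_2\,dt'\le C\|\partial_tw''\|_2\|\bW\|_2 .\qedhere
\]
\end{proof}

Now let $u^n$ be as in Theorem \ref{compact}, with $a^n$ and $\bG^n$ given by \eqref{vel}. Along a subsequence, $u^n\rightharpoonup u$ and $a^n\rightharpoonup\bar a$ weakly-$*$ in $L^\infty(\Omega_T)$. For a.e.\ $t$, the function $\bar a(t)$ is a conductivity.

We choose integers $j_n\to\infty$ such that $2^{-j_n}\ge\eps_n$ and
\begin{equation}\label{top}
\sup_{|y|\le2^{-j_n}}\|u^n(\cdot,\cdot+y)-u^n\|_2\to0 .
\end{equation}
If $\eps_n=0$, this is possible by the continuity of translations. If $\eps_n>0$, we take the largest $j_n$ with $2^{-j_n}\ge\eps_n$. The norm in \eqref{top} is then at most $|y|\,\|\nabla u^n\|_{L^2(\Omega_T)}+C|y|^{1/2}\le C\sqrt{\eps_n}$.

\begin{lemma}\label{demod}
Suppose that $\sigma$ excites $f$, and put $\bE^f(t):=\nabla P[\bar a(t)]f$. Then the sequence $J_1\dv(u^n\bE^f)$ is relatively compact in $L^2(\R^{1+d})$.
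\end{lemma}

\begin{proof}
Define $\beta$ by $4\beta=s(r-2)/(2r-2)$, so that $4\beta<s$. Take $\alpha$ and $\theta_j$ from Definition \ref{exc}, and put $\gamma=\min\{\alpha,\beta\}$. For $0\le j\le j_n$ we write $\ell=2^{-j}$ and
\[
\bE_j^n:=R_j(\theta_j\bG^n).
\]
At each time this field is a gradient in $\Omega$ and vanishes outside $\Omega$.

\smallskip
1. \emph{Estimates at one scale.} We claim that
\begin{align}
\|\bE^n_j\|_2+\|\bE^n_j\|_r&\le C\ell^{-\beta},\label{e1}\\
\|(1-S_i)\bE^n_j\|_2&\le C\ell^{3\beta}\qquad\text{for }i\ge j-1,\label{e2}\\
\big\|S_j\big(R_j(\theta_jw\bG^n)-w\bE^n_j\big)\big\|_2&\le C\ell^{3\beta}\qquad\text{for }w=a^n\text{ and }w=u^n.\label{e3}
\end{align}
The bound \eqref{e1} follows from \eqref{code}. Lemma \ref{frozen} applies with $\theta=C^{-1}\ell^\beta\theta_j$. The symbol of $(1-S_i)R_j$ is supported in $|\tau|\le1/\ell$, $|\xi|\ge1/(4\ell)$. So the left side of \eqref{e2} is at most $C[\nabla(\theta_j\bG^n)]_\ell\le C\ell^{s-\beta}$. By Lemmas \ref{frozen} and \ref{product}, the function in \eqref{e3} is $O(\ell^{s-\beta})$ in $L^1$. It is $O(\ell^{-\beta})$ in $L^r$. Interpolation and the choice of $\beta$ give \eqref{e3}.

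\smallskip
2. \emph{The averaged pressure equation.} Let $\varphi\in L^2(0,T;H^1(\Omega))$ and $\bH=\mathbf 1_{\Omega_T}\nabla\varphi$. We multiply the pressure equation by $\theta_j$, apply $R_j$, and then test with $\varphi(t)$ at each time. This gives
\[
\iint R_j(\theta_ja^n\bG^n)\cdot\bH=\int_0^T\langle R_j(\theta_j\sigma),\varphi\rangle\,dt .
\]
The difference $R_j(\theta_ja^n\bG^n)-a^n\bE^n_j$ is $O(\ell^{-\beta})$ in $L^2$. We pair it with $\bH=S_j\bH+(1-S_j)\bH$. By \eqref{e3} and \eqref{code},
\begin{equation}\label{e4}
\Big|\iint a^n\bE^n_j\cdot\bH-\int_0^T\langle f,\varphi\rangle\,dt\Big|\le C\ell^\gamma\|\bH\|_2+C\ell^{-\beta}\|(1-S_j)\bH\|_2 .
\end{equation}

3. \emph{Comparison of consecutive scales.} For $j<j_n$ take $\bH=\mathbf 1_{(0,T)}(\bE^n_j-\bE^n_{j+1})$. By \eqref{e2}, $\|(1-S_i)\bH\|_2\le C\ell^{3\beta}$ for $i=j$ and $i=j+1$. We use \eqref{e4} at the levels $j$ and $j+1$ and subtract. The terms with $f$ cancel, so
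\[
\iint a^n|\bH|^2\le C\ell^\gamma\|\bH\|_2+C\ell^{2\beta}.
\]
Thus $\|\bH\|_2\le C\ell^\gamma$. Put $\bE^n:=\mathbf 1_{(0,T)}\bE^n_{j_n}$. Summing over the scales, we obtain
\begin{equation}\label{e5}
\|\bE^n-\bE^n_j\|_{L^2(\Omega_T)}\le C2^{-\gamma j}\qquad\text{for }0\le j\le j_n .
\end{equation}

For fixed $j$, the sequence $S_j\bE^n_j$ is bounded in $H^1(\R^{1+d})$. By \eqref{e2} and \eqref{e5}, it is within $C2^{-\gamma j}$ of $\bE^n$ in $L^2(\Omega_T)$ for large $n$. Hence $\bE^n$ is relatively compact in $L^2(\Omega_T)$.

Any limit point $\bE$ is a spatial gradient. For $\varphi\in C^\infty(\overline{\Omega_T})$ we have $\|(1-S_j)\bH\|_2\le C\ell^{1/2}$. As $\beta<\frac12$, the estimate \eqref{e4} with $j=j_n$ gives $\iint\bar a\,\bE\cdot\nabla\varphi=\int_0^T\langle f,\varphi\rangle\,dt$. Therefore
\begin{equation}\label{e6}
\bE^n\to\bE^f\qquad\text{in }L^2(\Omega_T).
\end{equation}

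4. \emph{Compactness of the divergence.} The multiplier $D_j:=S_{j-1}-S_{j-2}$ has its symbol supported in $2^{j-3}\le|\xi|\le2^{j-1}$, so $D_jS_j=D_j$. For $2\le j\le j_n$, the estimates \eqref{e5}, \eqref{e3} and Lemma \ref{frozen} give
\begin{align*}
\|J_1\dv D_j(u^n\bE^n)\|_2&\le\|J_1\dv D_jR_j(\theta_ju^n\bG^n)\|_2+C\ell^\gamma\\
&\le C[\dv(\theta_ju^n\bG^n)]_\ell+C\ell^\gamma\le C2^{-\gamma j}.
\end{align*}
By \eqref{e6} and $0\le u^n\le1$, property \eqref{top} also holds for the products $u^n\bE^n$. Hence $(1-S_{j_n-1})(u^n\bE^n)\to0$ in $L^2$. Since
\[
1-S_i=\sum_{j=i+2}^{j_n}D_j+(1-S_{j_n-1}),
\]
we conclude, using \eqref{e6} once more, that
\[
\limsup_{n\to\infty}\|(1-S_i)J_1\dv(u^n\bE^f)\|_2\le C2^{-\gamma i}\qquad\text{for every }i\ge0 .
\]
For fixed $i$, the symbol of $S_iJ_1\dv$ tends to zero at infinity. So this operator is compact from $L^2(\Omega_T)$ to $L^2(\R^{1+d})$, and the lemma follows.
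\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Put $z^n=u^n-u$, $\cT_0=J_1\partial_t$, and $\cT_i=J_1\partial_{x_i}$ for $1\le i\le d$.

Fix $\ell$. For large $n$, the part of $\cT_0u^n$ with frequencies $|(\tau,\xi)|\ge1/\ell$ has $L^2$ norm at most $\sqrt2\,[\partial_tu^n]_\ell\le C\ell^s$. The remaining part is relatively compact. So $\cT_0u^n$ is relatively compact in $L^2$. Together with Lemma \ref{demod} and $z^n\rightharpoonup0$, this gives
\begin{equation}\label{loc}
\cT_0z^n\to0,\qquad\sum_{i=1}^d\cT_i(E^f_iz^n)\to0\qquad\text{in }L^2,\quad\text{for all }f\in\mathcal F .
\end{equation}

For $e\in C_c^\infty(\Omega_T)$ the commutator $[\cT_i,e]$ is compact on $L^2$, by the commutation lemma of \cite{Ta2}. For any $e\in L^2(\Omega_T)$ we have $\|[\cT_i,e]z^n\|_{L^1(\Omega_T)}\le C\|e\|_2$, because $|z^n|\le1$. By density, $[\cT_i,e]z^n\to0$ in $L^1(\Omega_T)$ for every such $e$. So \eqref{loc} implies, along a diagonal subsequence,
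\[
\sum_{i=1}^dE^f_i\,\cT_iz^n\to0\quad\text{a.e.\ in }\Omega_T,\quad\text{for all }f\in\mathcal F .
\]
By (W), the vectors $\bE^f(t,x)$ span $\R^d$ for a.e.\ $(t,x)\in\Omega_T$. Hence $\cT_iz^n\to0$ a.e.\ in $\Omega_T$ for $1\le i\le d$. These sequences are bounded in $L^4$, so they tend to zero in $L^2(\Omega_T)$.

Let $\chi\in C_c^\infty(\Omega_T)$. Using the commutator again, we get $\cT_i(\chi z^n)\to0$ in $L^2(\R^{1+d})$ for $0\le i\le d$. By Rellich's theorem, $J_1(\chi z^n)\to0$ in $L^2$. Therefore
\[
\|\chi z^n\|_2^2=\|J_1(\chi z^n)\|_2^2+\sum_{i=0}^d\|\cT_i(\chi z^n)\|_2^2\to0 .
\]
Thus $u^n\to u$ in $L^1(\Omega_T)$. The convergence of the velocities follows from \eqref{cont} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps_n\to0^+$. By Proposition \ref{approx}(i) and Theorem \ref{compact}, a subsequence satisfies $u^{\eps_n}\to u$ a.e.\ and $\bv[u^{\eps_n}]\to\bv[u]$ in $L^2(\Omega_T)$. Moreover $\eps_n\nabla\eta(u^{\eps_n})\to0$ in $L^2(\Omega_T)$ and $\Sigma(u^{\eps_n})\to\Sigma(u)$ in $L^1(\Omega_T)$. So the limit satisfies \eqref{ent}. The compactness of the set of solutions follows from Proposition \ref{approx}(ii) and Theorem \ref{compact} with $\eps_n=0$.
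\end{proof}

\section{Statement for almost every flux and schedule}

We use the notion of ``almost every'' of Hunt, Sauer, Yorke \cite{HSY}. A Borel subset $\mathcal P$ of a Banach space is \emph{prevalent} if there is a random element $Z$, with compactly supported law, such that for every $x$ one has $x+Z\in\mathcal P$ almost surely. Supersets of such sets are also called prevalent, and the definition carries over to closed affine subspaces. Prevalent sets are dense and are stable under countable intersections. In finite dimension they are the sets of full Lebesgue measure.

Fix $0\le\vartheta<1$ and put
\[
\mathcal G:=\{g\in C^{1,\vartheta}[0,1]:\ g(0)=0,\ g(1)=1\}.
\]

\begin{theorem}\label{ae}
Let $X\subset\cH$ be a spanning subspace, for instance one of those in Proposition \ref{span}. Then {\rm(G)} and {\rm(W)} hold for a prevalent set of pairs
\[
(g,\sigma)\in\mathcal G\times C([0,T];X).
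\]
For each such pair, the \textbf{IBVP} has an entropy solution for all $h,m,K,u_0,u_b,c$ satisfying \eqref{data}.
\end{theorem}

\subsection{Proof of Theorem \ref{ae}. Explicit examples}

Let $\mathcal F=\{f_i\}$ be an orthonormal basis of $X$. Choose indices $i(n)$, $n\ge1$, so that each index recurs with bounded gaps. In finite dimension we run through the indices cyclically. Otherwise we let $2^{i(n)-1}$ be the largest power of two that divides $n$. Fix $\varpi\in C_c^\infty(0,1)$ with $\varpi(\frac12)\ne0$ and $\int\varpi^2=1$.

The set defined by (G) is a countable union of closed sets. For fixed $f,\alpha,\beta,C,j$, the set of schedules for which some $\theta_j$ satisfies \eqref{code} is closed, by the Arzel\`a-Ascoli theorem. The parameters can be taken rational. Hence the schedules that excite all $f_i$ form a Borel set.

\smallskip
1. \emph{The flux.} Choose $\vartheta<\vartheta_1<\kappa-1<1$. Let $y_{jl}$ be independent and uniformly distributed on $[-1,1]$, and put
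\[
\tilde g(k)=\sum_{j\ge1}2^{-(1+\vartheta_1)j}\sum_{l=0}^{2^j-1}y_{jl}\,\varpi(2^jk-l).
\]
The $j$-th term has norm at most $C2^{-(\vartheta_1-\vartheta)j}$ in $C^{1,\vartheta}$. So the law of $\tilde g$ has compact support, and $\tilde g(0)=\tilde g(1)=0$.

Let $g_0\in\mathcal G$ and $g=g_0+\tilde g$. Let $d_{jl}$ be the value of $g-g_I$ at the midpoint of $I=[l2^{-j},(l+1)2^{-j}]$. Call this interval \emph{flat} if $|d_{jl}|\le2^{-\kappa j}$. If the variables of all other levels are fixed, then
\[
d_{jl}=\text{const}+2^{-(1+\vartheta_1)j}\varpi(\tfrac12)\,y_{jl}.
\]
So, conditionally, the intervals of level $j$ are flat independently of each other, each with probability at most $C2^{-(\kappa-1-\vartheta_1)j}$. Take an integer $M$ with $M(\kappa-1-\vartheta_1)>1$. By the Borel-Cantelli lemma, almost surely there is $j_0$ such that no level $j\ge j_0$ has $M$ consecutive flat intervals.

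Given any interval $I\subset[0,1]$, take the least $j\ge j_0$ with $(M+1)2^{-j}\le|I|$. Then $2^{-j}\ge|I|/C$, with $C$ depending on $M$ and $j_0$. The interval $I$ contains an interval of level $j$ that is not flat. Therefore $2\max_I|g-g_I|\ge2^{-\kappa j}$, and (G) holds.

\smallskip
2. \emph{The schedule.} Let $s_{nl}$ be independent symmetric random signs, and put
\[
z_n(t)=\sum_{l\in\mathbb Z}s_{nl}\,\varpi(2^nt-l),\qquad\tilde\sigma(t)=\sum_{n\ge1}n^{-2}z_n(t)f_{i(n)} .
\]
The law of $\tilde\sigma$ has compact support in $C([0,T];X)$. Let $\sigma_0\in C([0,T];X)$ and $\sigma=\sigma_0+\tilde\sigma$. Fix an index $i$ and a rational $\beta\in(0,1)$.

For each $j$, let $n$ be the least integer with $n>(1+\beta/2)j$ and $i(n)=i$. Put $\theta_j=n^2z_n$. Since $n\le(1+\beta/2)j+C$, the first bound in \eqref{code} holds. We have
\[
\theta_j\sigma=\mathbf 1_{(0,T)}z_n^2f_i+n^2z_n\sigma',
\]
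where $\sigma'$ is uniformly bounded and independent of the signs $s_{nl}$, $l\in\mathbb Z$.

The function $z_n^2$ has period $2^{-n}$ and mean $1$, so $R_j(z_n^2)=1$. The kernel $\check\varrho_j$ of $R_j$ decays rapidly beyond the scale $2^{-j}$. Hence
\[
\|R_j(\mathbf 1_{(0,T)}z_n^2)-1\|_{L^2(0,T)}\le C2^{-j/2}.
\]
By the independence of the signs and the Cauchy-Schwarz inequality,
\begin{align*}
\mathbb E\,\|R_j(z_n\sigma')(t)\|_{\cH}^2&=\sum_l\mathbb E\,\Big\|\int\check\varrho_j(t-t')\,\varpi(2^nt'-l)\,\sigma'(t')\,dt'\Big\|_{\cH}^2\\
&\le C2^{-n}\|\check\varrho_j\|_{L^2(\R)}^2\le C2^{-\beta j/2}.
\end{align*}
So the series $\sum_j2^{\beta j/4}\|R_j(n^2z_n\sigma')\|^2_{L^2(0,T;\cH)}$ has finite expectation. Almost surely, the second bound in \eqref{code} then holds with $f=f_i$ and $\alpha=\beta/8$. There are countably many pairs $(i,\beta)$, so (W) holds almost surely.

Taking $Z=(\tilde g,\tilde\sigma)$ proves prevalence. The last assertion is Theorem \ref{main}. \qed

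\begin{remark}\rm
The perturbations can be chosen explicitly. Let $g_0\in\mathcal G\cap C^2$, let $\sigma_0:[0,T]\to\cH$ be Lipschitz, and let $\delta>0$ be arbitrary. Then (G) and (W) hold for
\[
g(k)=g_0(k)+\delta\sum_{j\ge1}64^{-j}\sin^2(16^j\pi k),\qquad
\sigma(t)=\sigma_0(t)+\delta\sum_{n\ge1}\frac{\cos(2^nt)}{n^2}\,f_{i(n)} .
\]

For (G), evaluate $g-g_I$ at the midpoint of $I=[l16^{-j},(l+1)16^{-j}]$. The $j$-th term contributes $\delta64^{-j}$, and the later terms contribute nothing. Bounding second derivatives, we see that the earlier terms contribute at most $\frac{\pi^2}{12}\delta64^{-j}$ in modulus, and that $g_0$ contributes $O(256^{-j})$. As in step 1, this gives (G) with $\kappa=3/2$.

For (W), take $\theta_j=2\delta^{-1}n^2\cos(2^nt)$, where $n$ is the least integer with $n>j$ and $i(n)=i$. The product of $\theta_j$ with the perturbation equals $f_i$ plus terms of frequency at least $2^j$, which $R_j$ removes. Since $R_j\theta_j=0$, the term $\sigma_0$ and the truncation to $(0,T)$ cause an error $O(n^22^{-j/2})$ in $L^2(0,T;\cH)$.

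If $g_0'>0$ on $[0,1]$ and $\delta$ is small, then $g$ is still increasing. In the planar case of two injectors and one producer, rates that are bounded away from zero keep their sign for small $\delta$. So the perturbed model retains its physical meaning.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AN} \textsc{Alessandrini G., Nesi V.,} \emph{Univalent $\sigma$-harmonic mappings,} Arch. Ration. Mech. Anal. \textbf{158} (2001), 155--171.

\bibitem{AKM} \textsc{Antontsev S.N., Kazhikhov A.V., Monakhov V.N.,} \emph{Boundary value problems in mechanics of nonhomogeneous fluids,} North-Holland, 1990.

\bibitem{Ar} \textsc{Arbogast T.,} \emph{The existence of weak solutions to single porosity and simple dual-porosity models of two-phase incompressible flow,} Nonlinear Anal. \textbf{19} (1992), 1009--1031.

\bibitem{CFG} \textsc{Castro \'A., Faraco D., Gebhard B.,} \emph{Entropy solutions to macroscopic IPM,} arXiv:2309.03637.

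\bibitem{CN} \textsc{Chemetov N., Neves W.,} \emph{The generalized Buckley-Leverett system: solvability,} Arch. Ration. Mech. Anal. \textbf{208} (2013), 1--24; arXiv:1011.5461.

\bibitem{Ch} \textsc{Chen Z.,} \emph{Degenerate two-phase incompressible flow I. Existence, uniqueness and regularity of a weak solution,} J. Differential Equations \textbf{171} (2001), 203--232.

\bibitem{CG} \textsc{Chouk K., Gess B.,} \emph{Path-by-path regularization by noise for scalar conservation laws,} arXiv:1708.00823.

\bibitem{CKMR} \textsc{Coclite G.M., Karlsen K.H., Mishra S., Risebro N.H.,} \emph{A hyperbolic-elliptic model of two-phase flow in porous media -- existence of entropy solutions,} Int. J. Numer. Anal. Model. \textbf{9} (2012), 562--583.

\bibitem{CMRW} \textsc{Coclite G.M., Mishra S., Risebro N.H., Weber F.,} \emph{Analysis and numerical approximation of Brinkman regularization of two-phase flows in porous media,} Comput. Geosci. \textbf{18} (2014), 637--659.

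\bibitem{EGH} \textsc{Eymard R., Gallou\"et T., Herbin R.,} \emph{Finite volume methods,} Handbook of Numerical Analysis, Vol. VII, North-Holland, 2000.

\bibitem{GG} \textsc{Galeati L., Gubinelli M.,} \emph{Prevalence of $\rho$-irregularity and related properties,} arXiv:2004.00872.

\bibitem{Ge} \textsc{G\'erard P.,} \emph{Microlocal defect measures,} Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem{Gr} \textsc{Gr\"oger K.,} \emph{A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations,} Math. Ann. \textbf{283} (1989), 679--687.

\bibitem{HSY} \textsc{Hunt B.R., Sauer T., Yorke J.A.,} \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces,} Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem{Ja} \textsc{J\"a\"askel\"ainen J.,} \emph{On reduced Beltrami equations and linear families of quasiregular mappings,} J. Reine Angew. Math. \textbf{682} (2013), 49--64; arXiv:1009.2614.

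\bibitem{LPS} \textsc{Lions P.-L., Perthame B., Souganidis P.E.,} \emph{Stochastic averaging lemmas for kinetic equations,} S\'eminaire Laurent Schwartz, EDP et applications, 2011--2012.

\bibitem{LP} \textsc{Luckhaus S., Plotnikov P.I.,} \emph{Entropy solutions to the Buckley-Leverett equations,} Siberian Math. J. \textbf{41} (2000), 329--348.

\bibitem{Me} \textsc{Mengual F.,} \emph{H-principle for the 2-dimensional incompressible porous media equation with viscosity jump,} Anal. PDE \textbf{15} (2022), 429--476.

\bibitem{Mey} \textsc{Meyers N.G.,} \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations,} Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 189--206.

\bibitem{Mu} \textsc{Murat F.,} \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$,} J. Math. Pures Appl. \textbf{60} (1981), 309--322.

\bibitem{Ot} \textsc{Otto F.,} \emph{Initial-boundary value problem for a scalar conservation law,} C. R. Acad. Sci. Paris \textbf{322} (1996), 729--734.

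\bibitem{Pa} \textsc{Panov E.Yu.,} \emph{Existence and strong pre-compactness properties for entropy solutions of a first-order quasilinear equation with discontinuous flux,} Arch. Ration. Mech. Anal. \textbf{195} (2010), 643--673.

\bibitem{ST} \textsc{Schroll H.J., Tveito A.,} \emph{Local existence and stability for a hyperbolic-elliptic system modeling two-phase reservoir flow,} Electron. J. Differential Equations (2000), No. 4.

\bibitem{Sz} \textsc{Sz\'ekelyhidi L., Jr.,} \emph{Relaxation of the incompressible porous media equation,} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 491--509.

\bibitem{Ta1} \textsc{Tartar L.,} \emph{Compensated compactness and applications to partial differential equations,} Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV, Pitman, 1979, 136--212.

\bibitem{Ta2} \textsc{Tartar L.,} \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations,} Proc. Roy. Soc. Edinburgh A \textbf{115} (1990), 193--230.

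\end{thebibliography}
\end{document}
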